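\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof:\/}}{\hfill $\Box$\vskip 0.1in}
\newcommand{\diam}{{\rm diam}}

\begin{document}
\title{A constant ratio for node-connectivity survivable networks \\ with metric costs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the {\sf Survivable Network} problem we seek a minimum-cost simple graph that has $r(u,v)$ internally-disjoint paths between every two nodes $u,v$. For arbitrary costs, even a polylogarithmic ratio is unlikely. For metric costs, Cheriyan and Vetta (STOC 2005) obtained a constant ratio when one subset of nodes should be $k$-connected, and ratio $O(\log k)$ for general requirements, where $k=\max r(u,v)$. We give a deterministic $O(1)$-approximation algorithm for metric costs and arbitrary requirements. The solution has maximum degree $O(k)$, and its cost is within a constant factor of the biset LP. In fact, we show that in a metric space node-connectivity costs only a constant times more than edge-connectivity: for every simple graph $G$ there is a graph of cost $O(c(G))$ on the same nodes, in which every pair has as many internally-disjoint paths as it has edge-disjoint paths in $G$.
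\end{abstract}

\section{Introduction}

\subsection{Problem definition and main results}

For nodes $u,v$ of an undirected graph $H$, let $\kappa_H(u,v)$ and $\lambda_H(u,v)$ be the maximum number of internally-disjoint and of edge-disjoint $uv$-paths, respectively. Costs $c \geq 0$ on the pairs of nodes are {\em metric} if they are symmetric and satisfy the triangle inequality; we set $c(v,v)=0$. We study the following problem.

\begin{center}
\fbox{\begin{minipage}{0.95\textwidth}
\noindent
{\sf Metric Survivable Network} \\
{\em Instance:} A set $V$ of $n$ nodes, metric costs $c$, and a requirement $r(u,v) \in \{0,\ldots,n-1\}$ for every pair of distinct nodes. \\
{\em Objective:} Find a minimum-cost simple graph $H$ on $V$ with $\kappa_H(u,v) \geq r(u,v)$ for all pairs.
\end{minipage}}
\end{center}

A pair with positive requirement is a {\em demand}. Let $r_v=\max_u r(u,v)$ and $k=\max_v r_v$.

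We use two lower bounds. The first ignores node failures and allows parallel edges. Let $\delta(S)$ be the set of pairs with exactly one node in $S$, and let $\tau$ be the optimal value of
\[
\mbox{\bf (P)} \qquad
\min\Big\{\, c(x)=\sum_e c_e x_e \ : \ x(\delta(S)) \geq r(u,v) \ \ \forall u \in S,\ v \notin S; \ \ x \geq 0 \,\Big\} .
\]
The second looks only at degrees. For each $v$, fix a list of $V$ by nondecreasing distance from $v$ that starts with $v$. Let $B(v,m)$ be the set of its first $m$ nodes, let $\rho(v,m)$ be the distance from $v$ to its $m$th node, and let
\[
\sigma(v,m)=\sum_{j=1}^m \rho(v,j), \qquad \sigma=\sum_{v \in V} \sigma(v,r_v+1).
\]
In a feasible solution $v$ has $r_v$ distinct neighbors, so the optimum is at least $\max\{\tau,\sigma/2\}$. We prove that this bound is tight up to a constant.

\begin{theorem} \label{t:main}
{\sf Metric Survivable Network} has a deterministic polynomial time algorithm that returns a feasible solution $H$ with the following properties.
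\begin{itemize}
\item[{\em (i)}] The cost of $H$ is $O(\tau+\sigma)$. Thus the approximation ratio is an absolute constant.
\item[{\em (ii)}] The maximum degree of $H$ is $O(k)$.
\end{itemize}
\end{theorem}

A {\em biset} is a pair $\hat{S}=(S,S^+)$ with $S \subseteq S^+ \subseteq V$, and its {\em boundary} is $\Gamma(\hat{S})=S^+ \setminus S$. An edge {\em covers} $\hat{S}$ if it joins $S$ to $V \setminus S^+$. The standard relaxation for node-connectivity problems is the {\em biset LP} (see \cite{FJW,N}). It asks that $0 \leq x \leq 1$, and that the edges covering $\hat{S}$ have total value at least $r(u,v)-|\Gamma(\hat{S})|$ whenever $u \in S$ and $v \notin S^+$. Its value is also at least $\max\{\tau,\sigma/2\}$. Hence for metric costs the biset LP has a constant integrality gap.

\subsection{Related work and applications}

The problem in which all pairs have requirement $k$ is {\sf $k$-Connected Subgraph}. For arbitrary costs, Nutov \cite{N} obtained ratio $O(\log k \cdot \log\frac{n}{n-k})$ by covering crossing biset-families, and asked whether the augmentation version has a constant ratio for all $k$. Belgi and Nutov recently answered this question \cite{BN1} and gave a constant ratio for {\sf $k$-Connected Subgraph} itself \cite{BN2}.

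These results do not extend to non-uniform requirements. With arbitrary costs, {\sf Subset $k$-Connected Subgraph}, in which only the pairs inside a given subset have requirement $k$, is hard to approximate within $2^{\log^{1-\epsilon} n}$ unless NP has quasi-polynomial time algorithms \cite{KKL}. For general requirements, Chuzhoy and Khanna \cite{CK} gave ratio $O(k^3 \log n)$, and a factor $k^{\Omega(1)}$ is unavoidable \cite{CCK}. In contrast, the edge-connectivity version has ratio $2$ for all costs and requirements \cite{J}. So an analogue of this last result for node-connectivity needs an assumption on the costs.

For metric costs, Khuller and Raghavachari \cite{KR} obtained a constant ratio for {\sf $k$-Connected Subgraph}, and Chan, Fung, Lau and Yung \cite{CFLY} added degree bounds. The work closest to ours is that of Cheriyan and Vetta \cite{CV}. They gave a constant ratio for {\sf Subset $k$-Connected Subgraph} and ratio $O(\log k)$ for general requirements. To our knowledge, the latter ratio has not been improved since.

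Cheriyan and Vetta also showed that any simple $k$-edge-connected graph can be replaced by a $k$-connected one of at most $22$ times its metric cost. Applying Theorem~\ref{t:main} with $r=\lambda_G$, for which $\tau \leq c(G)$ and $\sigma \leq 2c(G)$, we get such a statement for all local connectivities at once.

\begin{corollary} \label{c:edge}
Given metric costs and a simple graph $G$ on $V$, one can compute in polynomial time a simple graph $H$ on $V$ such that $c(H)=O(c(G))$ and $\kappa_H(u,v) \geq \lambda_G(u,v)$ for all $u,v$.
\end{corollary}

Since $\kappa \leq \lambda$ in every graph, Corollary~\ref{c:edge} transfers algorithms from edge-connectivity to node-connectivity even when the requirements are not fixed in advance.

\begin{corollary}
Let $\pi \geq 0$ be a penalty function that is non-increasing in the connectivity of every pair. For metric costs, ratio $\alpha$ for minimizing $c(H)+\pi(\lambda_H)$ over simple graphs implies ratio $O(\alpha)$ for minimizing $c(H)+\pi(\kappa_H)$. In particular, by \cite{HKKN}, the prize-collecting version of {\sf Metric Survivable Network} has a constant ratio.
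\end{corollary}

The ratio $O(\log k)$ of \cite{CV} comes from splitting the requirements into geometric classes and solving each class separately. Any algorithm that pays for the classes separately loses such a factor. To see this, start with one edge, and $j$ times replace every edge $ab$ by two paths $a\,u\,b$ and $a\,u'\,b$. The resulting graph has $4^j$ edges; let $c$ be its shortest-path metric. Give each pair $u,u'$ created in step $h$ its edge-connectivity $2^{j-h+1}$ as a requirement. The $2 \cdot 4^{h-1}$ nodes of step $h$ are at distance at least $2^{j-h+1}$ from each other. Hence each of the $j=\log_2 k$ classes alone costs $\Omega(4^j)$, while by Corollary~\ref{c:edge} all of them together cost $O(4^j)$.

Our algorithm builds one network for all classes. It attaches the demands to pairwise disjoint sets of nodes, called clouds, and solves a single edge-connectivity problem between the clouds. Each cloud is then replaced by an expander. This gives a graph of bounded degree that has a constant fraction of the required node-connectivity. A constant power of this graph has the full connectivity, and by the triangle inequality it costs only a constant times more.

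Several ingredients are known. The bound $\sigma$, and attaching terminals to the nearest neighbors of a center, are from \cite{CV}. The centers are chosen as in facility location \cite{STA}. Reducing degrees by splitting-off is the parsimonious property of \cite{GB}. Replacing a node by an expander goes back at least to \cite{PY}, and it is classical that taking powers increases connectivity. The new parts are the construction of clouds that are disjoint across all classes, and the way these tools are combined to meet the requirements exactly.

\section{Proof of Theorem~\ref{t:main}}

The solution $H$ is the union of three graphs $H_1,H_2,H_3$, with loops and repeated edges dropped. For a vector $x \geq 0$ on the pairs, let $\lambda_x(u,v)$ be the minimum of $x(\delta(S))$ over the sets $S$ that separate $u$ from $v$, and let $\lambda_x(v,v)=\infty$. We often use the inequalities
\begin{equation} \label{e:basic}
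\lambda_x(u,w) \geq \min\{\lambda_x(u,v),\lambda_x(v,w)\}, \qquad
|\rho(u,m)-\rho(v,m)| \leq c(u,v).
\end{equation}
Feasibility will be verified by the next lemma, in which a single node counts as a path.

\begin{lemma} \label{l:link}
Let $P,P'$ be sets of $q$ nodes each. Suppose that in $H$, node $s$ is adjacent to all of $P \setminus \{s\}$, node $t \neq s$ is adjacent to all of $P' \setminus \{t\}$, and no set of fewer than $q$ nodes meets all the paths from $P$ to $P'$. Then $\kappa_H(s,t) \geq q-1$.
\end{lemma}
\begin{proof}
By Menger's Theorem there are $q$ disjoint paths from $P$ to $P'$. Each path that avoids $s$ and $t$ extends to an $st$-path, so we are done if at most one path meets $\{s,t\}$. Otherwise exactly two do, and one of them contains $s$ but not $t$. Its part from $s$ to $P'$, followed by an edge to $t$, is one more $st$-path.
\end{proof}

\subsection{Centers and sites}

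The {\em class} of a demand $st$ is the power $L$ of $5/4$ such that
\[
L \leq r(s,t)+1<5L/4 .
\]
Note that $L>8/5$ and $r(s,t) \geq L/2$. Let $a_L=\lceil 3L/4 \rceil$, so $3L/4 \leq a_L<11L/8$. Let $T_L$ be the set of ends of the demands of class $L$; these are the {\em terminals} of the class. For $v \in T_L$, let $q_L(v)$ be the maximum of $r(v,u)+1$ over the demands $vu$ of class $L$, and let $\rho_L(v)=\rho(v,a_L)$.

The ratio $\sigma(v,m)/m$ is nondecreasing in $m$, and $\sum_L q_L(v) \leq \frac{25}{4}(r_v+1)$. Also,
\[
\sigma(v,q_L(v)) \geq (q_L(v)-a_L+1)\,\rho_L(v) \geq L\rho_L(v)/4 .
\]
Therefore
\begin{equation} \label{e:sigma}
\sum_L \sum_{v \in T_L} \sigma(v,q_L(v)) \leq 7\sigma, \qquad
\sum_L \sum_{v \in T_L} L\rho_L(v) \leq 28\sigma .
\end{equation}

For each class $L$, scan $T_L$ by nondecreasing $\rho_L$. If some center already chosen in this class is within distance $2\rho_L(v)$ of the current terminal $v$, assign $v$ to it. Otherwise $v$ becomes a {\em center} and is assigned to itself. The {\em core} of a center $w$ is $B(w,a_L)$.

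Distinct centers $w,w'$ of class $L$ satisfy $c(w,w')>2\max\{\rho_L(w),\rho_L(w')\}$, so their cores are disjoint. Both cores are within distance $c(w,w')+\rho_L(w')$ of $w$. Hence $2a_L \leq n$ and
\begin{equation} \label{e:far}
\rho(w,2a_L)<\tfrac{3}{2}\,c(w,w') .
\end{equation}

The graph $H_1$ is as follows: for every $L$ and every $v \in T_L$ with center $w$, join $v$ to the nodes of $B(w,q_L(v))$. By (\ref{e:basic}), these edges cost at most
\[
\sigma(v,q_L(v))+2q_L(v)\,c(v,w) \leq \sigma(v,q_L(v))+5L\rho_L(v) .
\]
Thus $c(H_1)=O(\sigma)$, by (\ref{e:sigma}).

If the ends of a demand $st$ have the same center $w$ in the class of $st$, then $H_1$ satisfies it: apply Lemma~\ref{l:link} with $P=P'=B(w,r(s,t)+1)$. Call the other demands {\em remote}. A {\em site} is a pair $i=(L_i,w_i)$ such that $w_i$ is the center, in class $L_i$, of an end of a remote demand of this class. For a site $i$ write
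\[
a_i=a_{L_i}, \qquad \rho_i=\rho(w_i,a_i), \qquad R_i=\rho(w_i,2a_i) .
\]

Take an optimal solution of {\bf (P)}. For every $L$ and $v \in T_L$, add $q_L(v)$ units on the pair formed by $v$ and its center. Call the resulting vector $x'$. By (\ref{e:basic}) and (\ref{e:sigma}),
\begin{equation} \label{e:x1}
c(x')=O(\tau+\sigma), \qquad
\lambda_{x'}(w_i,w_j) \geq r(s,t) \ \mbox{ for each remote demand $st$ with sites $i,j$.}
\end{equation}

The bound $\sigma$ only pays for a terminal to reach as many nodes as its requirement. The next lemma shows that each site can afford a constant factor more.

\begin{lemma} \label{l:radii}
$\sum_i a_iR_i=O(\tau+\sigma)$.
\end{lemma}
\begin{proof}
Call a site $i$ {\em isolated} if $R_i>8\rho_i$. The other sites contribute $O(\sigma)$, by (\ref{e:sigma}).

Fix a node $z$ and a number $R$. We claim that the isolated sites $j$ with $R_j \leq R$ whose cores contain $z$ satisfy $\sum_j R_j \leq 12R$. There is at most one such site in each class. Let $j,j'$ be two of them with $L_{j'} \geq (5/4)^6 L_j$. Since $(5/4)^6>11/3$, we have $a_{j'} \geq 2a_j$, and (\ref{e:basic}) gives
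\[
\tfrac{7}{8}R_j<R_j-\rho_j \leq \rho(z,2a_j) \leq \rho(z,a_{j'}) \leq 2\rho_{j'}<\tfrac{1}{4}R_{j'} .
\]
So $R_j<R_{j'}/2$. Split the classes by their exponent modulo $6$. Each of the six parts contributes at most $2R$, and the claim follows.

Now repeatedly {\em select} a remaining isolated site $i$ with $R_i$ maximum, and remove all the remaining isolated sites $j$ with $c(w_i,w_j) \leq 2R_i/3$, including $i$. The nodes in the cores of the removed sites are at distance less than $R_i$ from $w_i$, so there are fewer than $2a_i$ of them. Applying the claim to each of these nodes, we see that the removed sites satisfy $\sum_j a_jR_j \leq 24a_iR_i$. It therefore suffices to bound the sum over the selected sites.

For a selected site $i$ let $f_i(v)=\min\{c(w_i,v),R_i/3\}$. By (\ref{e:far}) and (\ref{e:x1}), there is a center $w'$ with $c(w_i,w')>2R_i/3$ and $\lambda_{x'}(w_i,w') \geq L_i/2$. Every ball around $w_i$ of radius less than $R_i/3$ separates $w_i$ from $w'$. Integrating over the radius, we get
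\[
\sum_{uv} x'_{uv}\,|f_i(u)-f_i(v)| \geq L_iR_i/6 .
\]
Distinct selected sites satisfy $c(w_i,w_j)>(R_i+R_j)/3$, so every node $v$ has $f_i(v)<R_i/3$ for at most one selected $i$. Hence $\sum_i |f_i(u)-f_i(v)| \leq 2c(u,v)$ for all $u,v$. Consequently, the selected sites satisfy $\sum_i L_iR_i \leq 12c(x')=O(\tau+\sigma)$.
\end{proof}

\subsection{Clouds}

The sets $B(w_i,2a_i)$ may overlap heavily. We replace them by subsets of the parts of one partition. These parts are the {\em clouds}.

\begin{lemma} \label{l:clouds}
One can compute in polynomial time a partition ${\cal Q}$ of $V$, and for every site $i$ a set $D_i$ of $2a_i$ nodes contained in one part of ${\cal Q}$, such that:
\begin{itemize}
\item[{\em (i)}] Every node of $D_i$ is within distance $24R_i$ of $w_i$.
\item[{\em (ii)}] $\sum_{Q \in {\cal Q}} |Q|\,\diam(Q) \leq 64\sum_i a_iR_i$.
\end{itemize}
\end{lemma}
\begin{proof}
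The {\em scale} of a site $i$ is $0$ if $R_i=0$, and otherwise is the least integer power of $4$ that is at least $R_i$. Start with the partition into singletons, and process the scales of the sites in increasing order. We only merge parts. We maintain that when scale $\theta$ starts, every part has diameter at most $\theta$.

Scan the sites of scale $\theta$ by nonincreasing $a_i$. If an earlier leader $j$ of this scale has $c(w_i,w_j) \leq 4\theta$, then $i$ {\em follows} one such $j$. Otherwise $i$ is a {\em leader} and follows itself.

For a leader $j$, consider the parts that meet $B(w_j,2a_j)$ when the scale starts. Together they have at least $2a_j$ nodes, all within distance $2\theta$ of $w_j$. In particular, different leaders consider different parts. If one of these parts has at least $2a_j$ nodes, call it $M_j$. Otherwise, merge them one at a time until the union $M_j$ has at least $2a_j$ nodes. In this case $|M_j|<4a_j$ and $\diam(M_j) \leq 4\theta$. The next scale is at least $4\theta$, so the invariant is maintained.

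If $i$ follows $j$, then $a_i \leq a_j$, and we let $D_i$ be any $2a_i$ nodes of $M_j$. They are within distance $6\theta \leq 24R_i$ of $w_i$, which proves (i). Every final part that is not a singleton was created by a merge of a distinct leader $j$. It contributes at most $4a_j \cdot 4\theta \leq 64a_jR_j$, which proves (ii).
\end{proof}

\subsection{Proof of part (i)}

For a graph $X$ and a node set $A$, let $N_X[A]$ consist of $A$ and its neighbors, and let $d_X(A)$ be the number of edges leaving $A$. The {\em $\ell$th power} of $X$ joins every two nodes that are connected in $X$ by a path of at most $\ell$ edges.

\begin{fact} \label{f:exp}
There are constants $\Delta_0,\Delta_1$ such that on every nonempty finite set $U$ one can construct in polynomial time:
\begin{itemize}
\item[{\em (i)}] A multigraph $X_0(U)$ of maximum degree at most $\Delta_0$, in which every $A \subseteq U$ has $d(A) \geq 2\min\{|A|,|U \setminus A|\}$.
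\item[{\em (ii)}] A graph $X(U)$ of maximum degree at most $\Delta_1$, in which every $A \subseteq U$ has $|N[A]| \geq \min\{64|A|,\frac{63}{64}|U|\}$.
\end{itemize}
\end{fact}
\begin{proof}
Gabber and Galil \cite{GG} construct, for every $m$, a multigraph on $m^2$ nodes with bounded degree and edge expansion bounded away from zero. For (i), take $m=\lceil \sqrt{|U|} \rceil$, map the nodes onto $U$ with at most $4$ preimages per node, and take a constant number of copies of each edge.

In $X_0(U)$, passing from $A$ to $N[A]$ adds at least $(2/\Delta_0)\min\{|A|,|U \setminus A|\}$ nodes. A constant number of such steps either multiplies $|A|$ by $64$ or reaches half of $U$. In the latter case, a constant number of further steps leaves out at most $|U|/64$ nodes. So a constant power of $X_0(U)$ satisfies (ii).
\end{proof}

After the allowed number of failures, a terminal may be left with a single neighbor. The following gadget guarantees that it still reaches many nodes of its cloud.

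\begin{lemma} \label{l:gadget}
Let $L$ be a class, and let $C,D \subseteq V$, possibly intersecting, with $|C| \leq 5L/4$ and $|D|=2a_L$. One can construct a graph $Y=Y(C,D)$ on $C \cup D$ of maximum degree $O(1)$ with the following property. For all $P \subseteq C$ and $Z \subseteq V$ with $|Z|<|P|$, at least $L/8$ nodes of $D$ are reachable from $P \setminus Z$ in $Y-Z$.
\end{lemma}
\begin{proof}
Let $U=C \cup D$ and $W=D \setminus C$. Then $|U| \leq 4L$ and $|W| \geq L/4$, so there is a map $\varphi:U \to W$ with at most $16$ preimages per node. Let $Y$ consist of $X(U)$ and of the edges from each $u \in U$ to the nodes of $N_{X(W)}[\{\varphi(u)\}]$. The degrees in $Y$ are bounded by a constant.

Let $A$ be the set of nodes reachable from $P \setminus Z$ in $Y-Z$. Then $N_Y[A] \subseteq A \cup Z$. Since $|Z|<|P|$, we have $|Z \setminus P|<|P \setminus Z| \leq |A|$. As $W$ is disjoint from $P$, this gives
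\[
|N_Y[A] \cap W| \leq |A|+|Z \setminus P|<2|A| .
\]
On the other hand, $N_Y[A] \cap W$ contains $N_{X(W)}[\varphi(A)]$, which has at least $\min\{4|A|,\frac{63}{64}|W|\}$ nodes. Hence $2|A|>\frac{63}{64}|W|>L/8$, and so $|A|>L/16 \geq |U|/64$.

By the expansion of $X(U)$, the set $N_Y[A]$ now misses at most $|U|/64 \leq L/16$ nodes of $U$. Thus $|A \cap D| \geq 3L/2-L/16-|Z| \geq 3L/16$.
\end{proof}

For a site $i$ let $C_i=B(w_i,\lfloor 5L_i/4 \rfloor)$. Let $H_2$ be the union of the graphs $Y(C_i,D_i)$. Each has $O(a_i)$ edges of cost $O(R_i)$, so $c(H_2)=O(\tau+\sigma)$ by Lemma~\ref{l:radii}.

It remains to connect the clouds. The following theorem, proved in Section~\ref{s:backbone}, turns fractional edge-connectivity between the parts of a partition into node-connectivity, and gains any prescribed constant factor.

\begin{theorem} \label{t:backbone}
Fix a positive integer $\beta$. Given metric costs, a vector $x \geq 0$, a partition ${\cal Q}$ of $V$, and a node $p(Q)$ in each part $Q$, one can compute in polynomial time a graph $F$ on $V$ of maximum degree $O(1)$ and cost $O\big(c(x)+\sum_{Q} |Q|\,\diam(Q)\big)$ with the following property. For every biset $\hat{S}$ that no edge of $F$ covers, and all $Q,Q' \in {\cal Q}$, not necessarily distinct,
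\[
|\Gamma(\hat{S})| \geq \beta \cdot \min\big\{\,|S \cap Q|,\ |Q' \setminus S^+|,\ \lfloor \lambda_x(p(Q),p(Q')) \rfloor \,\big\} .
\]
The hidden constants depend only on $\beta$.
\end{theorem}

Take ${\cal Q}$ from Lemma~\ref{l:clouds}, choose $p(Q) \in Q$ arbitrarily, and let $Q_i$ be the cloud that contains $D_i$. Obtain $x''$ from $x'$ by two additions:
\begin{itemize}
\item For every site $i$ and $z \in D_i \setminus \{w_i\}$, add one unit on the pair $\{w_i,z\}$.
\item For every cloud $Q$ and $z \in Q \setminus \{p(Q)\}$, add one unit on the pair $\{z,p(Q)\}$.
\end{itemize}
By Lemmas \ref{l:radii} and \ref{l:clouds}, $c(x'')=O(\tau+\sigma)$. A cut that separates $w_i$ from $p(Q_i)$ separates each $z \in D_i$ from one of these two nodes. Hence $\lambda_{x''}(w_i,p(Q_i)) \geq 2a_i$. By (\ref{e:basic}) and (\ref{e:x1}), every remote demand $st$ with sites $i,j$ then satisfies
\begin{equation} \label{e:x2}
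\lambda_{x''}(p(Q_i),p(Q_j)) \geq r(s,t) .
\end{equation}
Let $H_3$ be the graph given by Theorem~\ref{t:backbone} for $x''$, ${\cal Q}$ and $\beta=10$. Then $H=H_1 \cup H_2 \cup H_3$ has cost $O(\tau+\sigma)$, and all the steps run in polynomial time.

We show that $H$ satisfies every remote demand $st$. Let $L$ be its class and $i,j$ its sites. Let $q=r(s,t)+1$, $P=B(w_i,q) \subseteq C_i$, and $P'=B(w_j,q) \subseteq C_j$. By Lemma~\ref{l:link}, it suffices to rule out a set $Z$ with $|Z|<q$ that meets all the paths from $P$ to $P'$ in $H$.

Suppose that $Z$ is such a set. Let $S$ be the set of nodes reachable from $P \setminus Z$ in $H-Z$. No edge of $H$ covers the biset $\hat{S}=(S,S \cup Z)$, and the nodes reachable from $P' \setminus Z$ in $H-Z$ lie outside $S^+$. By Lemma~\ref{l:gadget},
\[
|S \cap Q_i| \geq L/8, \qquad |Q_j \setminus S^+| \geq L/8 .
\]
Since $r(s,t) \geq L/2$, Theorem~\ref{t:backbone} and (\ref{e:x2}) give $|Z| \geq 10L/8>q$. This contradiction proves part (i).

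\subsection{Proof of part (ii)}

The graph $H_3$ has bounded degree. We modify $H_1$ and $H_2$, without changing the order of their cost, so that class $L$ contributes $O(L)$ to each degree. Summing over the classes then gives $O(k)$. If $2a_L>n$ for some class, then $n=O(k)$ and there is nothing to prove. So fix a class $L$, assume that $m=2a_L \leq n$, and write $R(w)=\rho(w,m)$ for each center $w$ of the class.

\paragraph{Hubs and ties.}
A {\em hub} is a set of $m$ nodes. To {\em tie} two hubs $D,D'$ means to add the graph $X(D \cup D')$, at cost $O(L \cdot \diam(D \cup D'))$. Let $|Z|<5L/4$, let $A$ be a union of components of $H-Z$, and let $D,D'$ be tied. We claim that
\begin{equation} \label{e:tie}
|A \cap D| \geq L/8 \quad \Longrightarrow \quad |A \cap D'| \geq L/8 .
\end{equation}
Indeed, $|D \cup D'|<11L/2$, so by Fact~\ref{f:exp}(ii) the set $A \cup Z$ misses at most $11L/128$ nodes of $D \cup D'$. Thus $|A \cap D'| \geq 3L/2-5L/4-11L/128>L/8$.

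We use the following {\em $\gamma$-grouping} of a set of centers twice. Scan the centers by nondecreasing $R$. The current center $w$ joins the group of an earlier head within distance $\gamma R(w)$ if there is one, and otherwise is the {\em head} of a new group. Distinct heads $w,w'$ satisfy $c(w,w')>\gamma\max\{R(w),R(w')\}$. If $w^-$ immediately precedes $w$ in its group, then $R(w^-) \leq R(w)$ and $c(w^-,w) \leq 2\gamma R(w)$.

\paragraph{Lists with bounded overlap.}
Apply the $2$-grouping to all the centers of the class. For a head $w$ let $D(w)=B(w,m)$; these hubs are pairwise disjoint. For any other center $w$, let $D(w)$ be the union of the cores of $w$ and $w^-$. Then $D(w)$ is a hub within distance $5R(w)$ of $w$, and every node is in at most $3$ of these hubs.

List the nodes within distance $R(w)/3$ of $w$ by nondecreasing distance, followed by the remaining nodes of $D(w)$. Let $C(w)$ be the first $\lfloor 5L/4 \rfloor$ nodes of this list. The $j$th node of $C(w)$ is within distance $15\rho(w,j)$ of $w$. By (\ref{e:far}), the balls of radius $R(w)/3$ around different centers are disjoint, so every node is in at most $4$ lists.

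\paragraph{Attaching the terminals.}
Sort the terminals assigned to $w$ by nondecreasing distance from $w$, and cut the sequence into {\em blocks} of size $m$; the last block may be smaller. Join each terminal $v$ of the first block to the first $q_L(v)$ nodes of $C(w)$. For every block $D$ other than the last, do the following.
\begin{enumerate}
\item Choose $C \subseteq D$ with $|C|=\lfloor 5L/4 \rfloor$, and add $Y(C,D)$.
\item Join every terminal of the next block to all the nodes of $C$.
\item Tie $D$ to the preceding block, or to $D(w)$ if $D$ is the first block.
\end{enumerate}
A terminal $v$ outside the first block has $R(w) \leq c(v,w) \leq 2\rho_L(v)$. Charge steps 1 and 3 to the first terminal after $D$. Then each terminal $v$ pays $O(\sigma(v,q_L(v))+L\rho_L(v))$, which sums to $O(\sigma)$ by (\ref{e:sigma}).

If $w$ has more than one block, declare $(L,w)$ to be a site. By the same inequality, this adds only $O(\sigma)$ to the sum in Lemma~\ref{l:radii}. We apply Lemma~\ref{l:clouds} to the enlarged set of sites.

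\paragraph{Attaching the sites.}
For each site $i$ of the class add $Y(C(w_i),D(w_i))$. Apply the $48$-grouping to the centers of these sites. For a head $w_j$, tie $D(w_j)$ to $D_j$. By Lemma~\ref{l:clouds}(i), the sets $D_j$ of the heads are pairwise disjoint. For any other $w_i$, tie $D(w_i)$ to $D(w_i^-)$, and redefine $D_i$ to be the set $D_j$ of its head, which is within distance $72R_i$ of $w_i$. These edges cost $O(a_iR_i)$ per site. Define $x''$ and $H_3$ as before, using the new sets $D_i$. The total cost remains $O(\tau+\sigma)$.

In class $L$, every node takes part in $O(1)$ gadgets and ties. It is joined to $O(L)$ terminals through lists and blocks, and has $O(L)$ edges as a terminal. So the degree bound holds.

Finally, consider a demand $st$ of class $L$, and let $q=r(s,t)+1$. For each of $s,t$, take the first $q$ nodes of the list, or any $q$ nodes of the set $C$, to which it was joined. Call these sets $P$ and $P'$. If $s,t$ have the same center and it has one block, then $P=P'$ and Lemma~\ref{l:link} applies. Otherwise their centers define sites $i,j$, possibly equal, and (\ref{e:x2}) holds. For $|Z|<q$, Lemma~\ref{l:gadget} and repeated use of (\ref{e:tie}) show that in $H-Z$ the set $P \setminus Z$ reaches at least $L/8$ nodes of $D_i$, and $P' \setminus Z$ reaches at least $L/8$ nodes of $D_j$. The argument that ends the proof of part (i) now applies unchanged, and part (ii) follows.

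\section{Proof of Theorem~\ref{t:backbone}} \label{s:backbone}

We use two known results on edge-connectivity.

\begin{theorem}[Jain \cite{J}] \label{t:jain}
Let $g$ be nonnegative integer requirements on the node pairs of a multigraph with nonnegative costs. Suppose that the cut LP, in which $0 \leq x \leq 1$ and $\lambda_x(u,v) \geq g(u,v)$ for all pairs, is feasible. Then one can find in polynomial time a subgraph with $\lambda(u,v) \geq g(u,v)$ for all pairs, of cost at most twice the value of this LP.
\end{theorem}

\begin{theorem}[Lov\'asz \cite{L}, Mader \cite{M}] \label{t:split}
Let $v$ be a node of a multigraph in which all degrees are even. The edges at $v$ can be paired so that replacing every pair $uv,vw$ by an edge $uw$ preserves the edge-connectivity between any two nodes other than $v$.
\end{theorem}

The operation in Theorem~\ref{t:split} is called {\em splitting off} $v$. A suitable pairing can be found by polynomially many max-flow computations. Loops that arise are discarded, which keeps all degrees even.

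For distinct parts $Q,Q'$ let
\[
g(Q,Q')=\min\big\{\,|Q|,\ |Q'|,\ \lfloor \lambda_x(p(Q),p(Q')) \rfloor \,\big\},
\]
and let $g(Q,Q)=\infty$. We first find a multigraph on the parts in which no part has more edges than its nodes can share among themselves.

\begin{lemma} \label{l:G1}
One can compute a multigraph $G_1$ with node set ${\cal Q}$ in which every $Q$ has degree at most $2|Q|$, and $\lambda_{G_1}(Q,Q') \geq 2g(Q,Q')$ for all distinct $Q,Q'$. If an edge $QQ'$ is given cost $c(p(Q),p(Q'))$, then $G_1$ costs at most $4c(x)$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{t:jain} to the multigraph on $V$ with $n$ copies of every pair, and to the requirements $g(Q,Q')$ between $p(Q)$ and $p(Q')$. The requirements are at most $n$, so spreading $\min\{x_e,n\}$ over the copies of each pair $e$ gives a feasible LP solution. Double the edges of the output. The result costs at most $4c(x)$.

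For each part $Q$, add a new node $Q$ at the location of $p(Q)$, and join it to $p(Q)$ by $2|Q|$ edges of cost zero. All degrees are even, and any two new nodes $Q,Q'$ have edge-connectivity at least $2g(Q,Q')$. Split off the nodes of $V$ one at a time. This preserves these connectivities and does not increase any degree. By the triangle inequality, it does not increase the cost.
\end{proof}

Next we construct a multigraph $G_2$ on $V$. On every part $Q$ put the expander $X_0(Q)$. Replace every edge $QQ'$ of $G_1$ by an edge from a node of $Q$ to a node of $Q'$, so that each node receives at most two such edges. The maximum degree of $G_2$ is at most $\Delta=\Delta_0+2$, and
\[
c(G_2) \leq 4c(x)+\Delta\sum_{Q \in {\cal Q}} |Q|\,\diam(Q) .
\]

\begin{lemma} \label{l:G2}
For all $A \subseteq V$ and $Q,Q' \in {\cal Q}$,
\[
d_{G_2}(A) \geq 2\min\{\,|A \cap Q|,\ |Q' \setminus A|,\ g(Q,Q')\,\} .
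\]
\end{lemma}
\begin{proof}
Call a part {\em inner} if more than half of its nodes are in $A$, and {\em outer} otherwise. A node is {\em misplaced} if it lies in an inner part but not in $A$, or in an outer part and in $A$. Let $\mu$ be the number of misplaced nodes. By Fact~\ref{f:exp}(i), at least $2\mu$ expander edges leave $A$.

If $Q$ is outer then $\mu \geq |A \cap Q|$, and if $Q'$ is inner then $\mu \geq |Q' \setminus A|$. In both cases we are done. Otherwise $Q$ is inner and $Q'$ is outer, so at least $2g(Q,Q')$ edges of $G_1$ join inner parts to outer parts. In $G_2$ each of them leaves $A$ unless it has a misplaced end, and at most $2\mu$ of them have such an end. Hence $d_{G_2}(A) \geq 2\mu+(2g(Q,Q')-2\mu)$.
\end{proof}

Let $\ell=\beta\Delta$, and let $F$ be the $\ell$th power of $G_2$. The degrees in $F$ are at most $\ell\Delta^\ell$. Every edge of $F$ costs at most as much as some path of $G_2$ with at most $\ell$ edges between its ends, and every edge of $G_2$ lies on at most $\ell^2\Delta^\ell$ such paths. Thus $c(F) \leq \ell^2\Delta^\ell c(G_2)$, as required.

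Let $\hat{S}$ be a biset that no edge of $F$ covers, let $Q,Q' \in {\cal Q}$, and let
\[
h=\min\big\{\,|S \cap Q|,\ |Q' \setminus S^+|,\ \lfloor \lambda_x(p(Q),p(Q')) \rfloor \,\big\} .
\]
Note that $h \leq g(Q,Q')$. Put $S_0=S$ and $S_{j+1}=N_{G_2}[S_j]$. Since $F$ does not cover $\hat{S}$, we have $S \subseteq S_j \subseteq S^+$ for all $j \leq \ell$. By Lemma~\ref{l:G2}, $d_{G_2}(S_j) \geq 2h$ for $j=0,\ldots,\ell-1$. Every edge leaving $S_j$ has an end in $S_{j+1} \setminus S_j$, so this layer has at least $2h/\Delta$ nodes. The $\ell$ layers are pairwise disjoint subsets of $\Gamma(\hat{S})$. Consequently,
\[
|\Gamma(\hat{S})| \geq \ell \cdot 2h/\Delta \geq \beta h .
\]
This proves Theorem~\ref{t:backbone}, and with it Theorem~\ref{t:main}.

\section{Concluding remarks and open problems}

The constant in Theorem~\ref{t:main} is very large, mainly because we take powers of expanders, and we have not tried to reduce it. It is open whether {\sf Metric Survivable Network} has a small ratio, such as the ratio $2$ known for edge-connectivity \cite{J} and for node-connectivity requirements in $\{0,1,2\}$ \cite{FJW}. Our proof uses the triangle inequality in almost every step, and it gives no improvement for arbitrary costs.

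Corollary~\ref{c:edge} also has a form that does not mention costs. Let $G$ be a connected simple graph. Apply the corollary to the shortest-path metric of every nonnegative length function on $G$, and use the minimax theorem. This gives a random graph $H$ with $\kappa_H \geq \lambda_G$, together with a routing of its edges along paths of $G$, in which every edge of $G$ has expected load $O(1)$. We do not know whether a single such graph $H$ can be routed with load $O(1)$ on every edge. A positive answer would give one graph that is cheap in all metrics simultaneously, and in which the degree of every node is within a constant factor of its degree in $G$.

\end{document}
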